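# Langlands duality for automorphic Lie algebras on surface singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a complete normal local ring $R$ of dimension two with finite residue field, and a connected reductive group $G$, we study the Lie algebras over $R$ defined by $G$-torsors on the punctured spectrum. On a Kleinian singularity these are the automorphic Lie algebras $\mathfrak g[[X,Y]]^{B\Gamma}$. We prove a class number formula for the distribution of characteristic polynomials in these Lie algebras, and show that the distribution does not change when $G$ is replaced by its Langlands dual. It follows that, on every normal surface singularity, $G$ and its dual have equally many geometric classes of torsors fixed by Frobenius. The residue characteristic is assumed large in terms of $G$ only. For Kleinian singularities we recover the duality for binary polyhedral groups conjectured by Kojima and Tachikawa and proved by Jin and Wang. For regular rings we obtain a two-dimensional version of the non-standard fundamental lemma, with a purely local proof.

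## 1. Introduction

An automorphic Lie algebra consists of meromorphic maps from a Riemann surface to a Lie algebra $\mathfrak g$ that commute with a group acting on both. These algebras grew out of Mikhailov's reduction group [Mi] and were introduced by Lombardo and Mikhailov [LM]. They have been studied one geometry at a time: on the sphere [KLS], on tori [KLO] and on the upper half plane [KLV].

Knibbeler [Kn] obtained a uniform construction on the sphere by treating all homogeneous degrees at once. It starts from the invariants of a binary polyhedral group $B\Gamma\subset SU(2)$ in $\mathfrak g[X,Y]$, and applies to those actions on $\mathfrak g$ that extend to $SU(2)$. That paper leaves open how common the other inner actions are. Behind this lies the first question of any classification: how many homomorphisms $B\Gamma\to G$ are there, up to conjugacy, for a given reductive group $G$? The explicit lists depend heavily on the Lie type (see [FR] for $E_8$).

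Kojima and Tachikawa [KT] found a uniform feature of these numbers. Guided by S-duality, they conjectured that the answer is the same for $G$ and its Langlands dual $G^\vee$, and they verified several families. Jin and Wang [JW] recently settled the conjecture.

The Lie algebra $\mathfrak g[X,Y]^{B\Gamma}$ lives on the Kleinian singularity $\mathbb C^2/B\Gamma$, and homomorphisms $B\Gamma\to G$ are the same as $G$-torsors on the complement of the singular point. If the sphere is replaced by another Riemann surface, the ring of invariant forms defines another normal surface singularity, and the situation changes completely. Only quotient singularities have finitely many indecomposable reflexive modules [Au, Es]. Simple elliptic singularities have continuous families of them [Ka], and among minimally elliptic singularities the classification is wild apart from the simple elliptic and cusp cases [DGK].

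In this paper we show that Langlands duality nevertheless holds on **every** normal surface singularity. Since there are moduli, we count points over a finite field. Theorem 2.1 states that $G$ and $G^\vee$ have equally many geometric classes of torsors fixed by Frobenius, and equally many indecomposable ones. Nothing is assumed about the singularity. It need not be graded, rational or Gorenstein, and it may have mixed characteristic.

The count follows from a finer statement, Theorem 2.2: the characteristic polynomials in the automorphic Lie algebras of $G$ and of $G^\vee$ have the same distribution. This has content even when there is no singularity. In that case its restriction to a smooth curve is Waldspurger's non-standard fundamental lemma for dual groups, proved by Ngô [Ng] by global methods. To our knowledge, Theorem 2.1 is new for every singularity that is not a quotient singularity, and Theorem 2.2 is new already for regular rings.

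The closest model for our proof is the work of Groechenig, Wyss and Ziegler [GWZ1, GWZ2] on the Hitchin fibration. They discard the singular fibres as a set of $p$-adic measure zero and compare the other fibres by arithmetic duality. We use no global curve and no moduli space. The second dimension of the local ring makes the bad characteristic polynomials a null set, and the class group of a spectral singularity takes the place of the Hitchin fibre. We rely on the regular centralisers of Donagi and Gaitsgory [DG] and Ngô [Ng]. Proposition 4.2 is a local counterpart of the duality of Prym varieties of Donagi and Pantev [DP]. Counting indecomposable objects through their endomorphisms is a familiar device, see for instance [Sc].

Section 2 introduces the Lie algebras, states the main theorems and describes automorphism groups. Section 3 proves the class number formula, and Section 4 the duality. Examples and applications follow in Section 5, and open questions in Section 6.

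## 2. Automorphic Lie algebras on surface singularities

### 2.1. Data of the singularity and main results

Let $R$ be a complete noetherian normal local ring of dimension two, with maximal ideal $\mathfrak m$ and finite residue field $k$ of order $q$ and characteristic $p$. It is an algebra over the ring $\mathbb Z_q$ of Witt vectors of $k$. The punctured spectrum $U=\operatorname{Spec}R\setminus\{\mathfrak m\}$ is regular of dimension one, and the residue field $\kappa(z)$ of each closed point $z$ is a local field.

We have $H^0(U,\mathcal O)=R$, and taking sections identifies vector bundles on $U$ with finitely generated reflexive $R$-modules. These modules are $\mathfrak m$-adically compact. The ring $R$ is finite and generically étale over a subring $P$ of the form $k[[u,v]]$ or $\mathbb Z_q[[u]]$ (Cohen, and Gabber [ILO, Exp. VI]). A finitely generated $R$-module is reflexive precisely when it is free over $P$.

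Fix a based root datum with an automorphism $\sigma$ of finite order. It defines a quasi-split connected reductive group $G$ over $\mathbb Z_q$, which is split if $\sigma=1$. The dual datum defines $G^\vee$. **We assume throughout that $p$ exceeds a bound that depends only on the root datum and $\sigma$.**

For a $G$-torsor $E$ on $U$ and a representation $Y$ of $G$, put $Y_E=H^0(U,E\times^GY)$. We call
$$\mathfrak A_E=\mathfrak g_E$$
the automorphic Lie algebra of $E$. Examples 5.1 and 5.2 explain the name.

Each finite extension $k'$ of $k$ gives an unramified extension of $R$, with punctured spectrum $U_{k'}$. Frobenius $F$ acts on the set of geometric classes of torsors,
$$\mathcal M(G)=\varinjlim_{k'}H^1(U_{k'},G).$$
A class is *indecomposable* if it is not induced from a proper Levi subgroup. Let $N(R,G)$ be the number of classes fixed by $F$, and $I(R,G)$ the number of those that are indecomposable.

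**Theorem 2.1.** *These numbers are finite, and*
$$N(R,G)=N(R,G^\vee),\qquad I(R,G)=I(R,G^\vee).$$

Let $T$ be the maximal torus of $G$, $r$ its dimension, $W$ the Weyl group and $\chi:\mathfrak g\to\mathfrak c=\mathfrak t/W$ the characteristic polynomial map. Fix a positive definite integral form on the cocharacter lattice that is invariant under $W$ and $\sigma$. It identifies $\mathfrak t$ and $\mathfrak c$ with their analogues for $G^\vee$. We obtain maps
$$\chi:\mathfrak A_E\to\mathfrak B:=\mathfrak c(R).$$

In Section 2.3 we attach to $E$ a linear algebraic group $A_E$ over $k$, such that $A_E(k)$ is the quotient of $\operatorname{Aut}(E)$ by a pro-$p$ group. The *mass* of $E$ is
$$m(E)=\frac{q^{\dim A_E}}{|A_E(k)|}.$$
Give $\mathfrak A_E$ the Haar measure of total volume $m(E)$. Let $\mu_G$ be the sum, over $E\in H^1(U,G)$, of the images of these measures in $\mathfrak B$.

**Theorem 2.2.** $\mu_G=\mu_{G^\vee}$.

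### 2.2. Data of reductive groups

We use the following facts.

**(G1)** Kostant's section $\mathfrak c\to\mathfrak g^{\rm reg}$ identifies $\mathfrak c$ with a free module of rank $r$. There is a nondegenerate invariant symmetric form on $\mathfrak g$, and for regular $x$ the self-dual sequence
$$0\to\mathfrak c^*\xrightarrow{(d\chi_x)^*}\mathfrak g\xrightarrow{[\,\cdot\,,x]}\mathfrak g\xrightarrow{d\chi_x}\mathfrak c\to0$$
is exact. The product $D$ of all roots is a function on $\mathfrak c$, and $D\circ\chi$ is a reduced polynomial on each geometric fibre of $\mathfrak g$.

**(G2)** The centralisers of regular elements descend to a smooth affine commutative group scheme $J$ over $\mathfrak c$. The map $[\mathfrak g^{\rm reg}/G]\to\mathfrak c$ is a $J$-gerbe, trivialised by Kostant's section.

**(G3)** Let $J^1$ be the smooth group scheme whose points over a $\mathfrak c$-scheme $S$ are the $W$-equivariant maps $S\times_{\mathfrak c}\mathfrak t\to T$. Then $J$ is an open subgroup of $J^1$, equal to it where $D\ne0$, and $J^1/J$ is killed by $2$. Below a point on exactly one root hyperplane $\alpha=0$, the geometric fibres of $J$ and $J^1$ are $\ker(\alpha)\times\mathbb G_a$ and $T^{s_\alpha}\times\mathbb G_a$.

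**(G4)** There is an embedding $G\subset GL(V)$ with a decomposition of $G$-modules $\operatorname{End}V=\mathfrak g\oplus\mathfrak n$. There are a $GL(V)$-equivariant polynomial map $f:Y\to Y'$ of representations and a vector $s\in Y$ such that $g\mapsto gs$ identifies $GL(V)/G$ with the scheme $f^{-1}(0)$. The tangent space $\mathfrak ns\cong\mathfrak n$ has a $G$-stable complement in $Y$, and $df_s$ embeds this complement in $Y'$ as a direct summand of $G$-modules.

In characteristic zero, (G1)–(G3) are due to Kostant and to Donagi and Gaitsgory; see [Ng, §§1.2, 2.1–2.4]. Fact (G4) follows from complete reducibility and the affineness of $GL(V)/G$. All these data can be chosen equivariantly for the pinned automorphism $\sigma$, and they involve finitely many schemes and morphisms of finite type. They therefore exist over some ring $\mathbb Z[1/N]$, and by twisting they exist for $G$ over $\mathbb Z_q$ when $p$ is large.

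We also take $p$ larger than $2|W|$, the determinant of the chosen form, and the degrees of the polynomial maps above. Among these maps we include the action on $Y$, written as an equivariant polynomial in $g$, $g^{-1}$ and $y$. The same is required for $G^\vee$ and for the finitely many Levi subgroups of Section 4.2.

An equivariant polynomial map of degree less than $p$ is built from equivariant multilinear maps. Hence it induces a map between the modules $Y_E$ that satisfies the usual $\mathfrak m$-adic Taylor estimates, and that reduces modulo $\mathfrak m$ to a morphism of affine spaces over $k$. Equivariant direct sum decompositions are inherited by the modules $Y_E$.

### 2.3. Automorphism groups

Fix $E$ and write $\mathfrak A=\mathfrak A_E$ and $\mathcal E=(\operatorname{End}V)_E=\mathfrak A\oplus\mathfrak n_E$. The group $K=\operatorname{Aut}(E)$ is the stabiliser of $s\in Y_E$ in $\mathcal E^\times$, so it is compact. For $n\ge1$ put
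$$K_n=K\cap(1+\mathfrak m^n\mathcal E),\qquad\mathfrak A_n=\mathfrak m^n\mathfrak A.$$
Let $\lambda(g)$ be the component of $g-1$ in $\mathfrak A$. This is the substitute for the logarithm used by Bardsley and Richardson [BR]. Let $A_E$ be the reduced stabiliser of $s\bmod\mathfrak m$ in the algebraic group of units of $\mathcal E/\mathfrak m\mathcal E$.

**Lemma 2.3.** *If $s'\in Y_E$ satisfies $f(s')=0$ and $s'\equiv s\bmod\mathfrak m^n$ with $n\ge1$, then $s'=hs$ for some $h\in1+\mathfrak m^n\mathcal E$.*

*Proof.* We have $df_s(s'-s)\equiv0\bmod\mathfrak m^{2n}$. By (G4), $s'-s\equiv xs\bmod\mathfrak m^{2n}$ for some $x\in\mathfrak m^n\mathfrak n_E$. Then $(1+x)^{-1}s'$ satisfies the hypothesis with $2n$ in place of $n$, and we iterate. ∎

**Proposition 2.4.**

1. *The map $g\mapsto g-1$, taken modulo $\mathfrak m^{2n}\mathcal E$, is an isomorphism $K_n/K_{2n}\cong\mathfrak A_n/\mathfrak A_{2n}$.*
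2. *The map $\lambda:K_1\to\mathfrak A_1$ is bijective and sends cosets of $K_n$ onto cosets of $\mathfrak A_n$.*
3. *We have $K/K_1=A_E(k)$ and $\dim A_E=\dim_k\mathfrak A/\mathfrak A_1$.*

*In particular $m(E)=[\mathfrak A:\mathfrak A_n]/[K:K_n]$ for all $n\ge1$.*

*Proof.* If $g\in K_n$, then the Lie algebra element $g-1$ kills $s$ modulo $\mathfrak m^{2n}$, so its component in $\mathfrak n_E$ vanishes modulo $\mathfrak m^{2n}$. Conversely, let $\xi\in\mathfrak A_n$. By Lemma 2.3, $(1+\xi)s=hs$ with $h\in1+\mathfrak m^{2n}\mathcal E$, and $h^{-1}(1+\xi)\in K_n$. This proves (1).

For $g\in K_1$ and $h\in K_n$ we have $\lambda(gh)\equiv\lambda(g)+\lambda(h)\bmod\mathfrak A_{n+1}$. Thus (2) follows from (1) by successive approximation.

An element of $A_E(k)$ lifts to $\mathcal E^\times$, and Lemma 2.3 corrects the lift to an element of $K$. Modulo $\mathfrak m$, the orbit of $s$ lies in $f^{-1}(0)$. Both the tangent space of this scheme at $s$ and the image of the differential of the orbit map are $\mathfrak n_E/\mathfrak m\mathfrak n_E$. The orbit therefore has the dimension of this space, which gives (3). ∎

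### 2.4. Finiteness

The first half of the next proof is a form of Maranda's theorem (cf. [Yo, Ch. 6]).

**Proposition 2.5.** *The set $H^1(U,G)$ is finite.*

*Proof.* A reflexive module $M$ of rank $\dim V$ is given by a homomorphism of $P$-algebras $\rho:R\to M_N(P)$, with $N$ fixed. These homomorphisms form a compact space. We show that conjugacy classes are open, so that there are finitely many.

The Hochschild complex of $\rho$ over $P$ has first cohomology $\operatorname{Ext}^1_R(M,M)$. This has finite length because $M$ is locally free on $U$. Let $\rho+\eta$ be another homomorphism, with $\eta\equiv0\bmod\mathfrak m_P^n$. Then $\eta$ is a cocycle modulo $\mathfrak m_P^{2n}$. By the Artin–Rees lemma there is a constant $c$, depending only on $\rho$, such that $\eta$ is congruent modulo $\mathfrak m_P^{2n-c}$ to the coboundary of a matrix $\xi\equiv0\bmod\mathfrak m_P^{n-c}$. Conjugation by $1\pm\xi$ replaces $n$ by $2n-2c$. For $n>2c$ this process converges and conjugates $\rho+\eta$ to $\rho$.

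Finally, the torsors $E$ with a given module $V_E$ are described by solutions of $f=0$ in a fixed module $Y_E$. By Lemma 2.3, solutions that agree modulo $\mathfrak m$ define isomorphic torsors. ∎

## 3. A class number formula

We call $a\in\mathfrak B$ *transversal* if $D(a)\in R$ is nonzero and has only simple zeros on $U$. Let $J_a$ be the pullback of $J$ to $\operatorname{Spec}R$. Since $J_a$ is affine, $J_a(U)=J_a(R)$. This group is an extension of $J_a(k)$ by a pro-$p$ group.

### 3.1. Transversal elements

The first lemma separates a function from its derivative, following an idea of Poonen [Po].

**Lemma 3.1.** *For almost all $\phi\in\mathfrak A_E$, the element $\chi(\phi)$ is transversal.*

*Proof.* Choose $0\ne w\in\mathfrak m$ such that $U'=\operatorname{Spec}R[1/w]$ is étale over $P$, and $\mathfrak A[1/w]$ has a basis $v_1,\dots,v_n\in\mathfrak A$. If $R$ has characteristic zero, we also arrange that $p$ is invertible on $U'$.

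Let $z$ be one of the finitely many points of $U\setminus U'$. The image of $\mathfrak A$ in $\mathfrak A\otimes\kappa(z)$ is a compact open subgroup, on which $D\circ\chi$ is a nonzero polynomial. Hence $D(\chi(\phi))$ is almost surely nonzero at $z$.

The derivation $\partial=\partial/\partial u$ extends to $R[1/w]$. It kills the subring $P'=k[[u^p,v]]$, respectively $P'=\mathbb Z_q$, and every prime of $U'$ meets $P'$ in a subgroup of infinite index. Write $D(x)$ for $D\circ\chi$ in the coordinates of the basis, and let $D^\partial$ be obtained by differentiating its coefficients. If $\phi$ has coordinates $x$ and $D(x)$ has a multiple zero on $U'$, then the section $(x,y)=(x,\partial x)$ meets the closed subscheme
$$Z:\qquad D(x)=0,\qquad D^\partial(x)+\sum_i\frac{\partial D}{\partial x_i}(x)\,y_i=0$$
of $\mathbb A^{2n}_{U'}$. Since $D$ is reduced on all fibres, the fibres of $Z$ have codimension at least two. Hence $\dim Z<2n$.

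Fix $\phi_0$, with coordinates $x_0$, and consider $\phi_0+\sum(t_i+ut_i')v_i$ for $t,t'\in(P')^n$. The corresponding section is $(x_0+t+ut',\ \partial x_0+t')$, which is the image of $(t,t')$ under an automorphism of $\mathbb A^{2n}_{U'}$. By Fubini's theorem and translation invariance, it suffices to prove the following claim.

*A closed subset $Z\subset\mathbb A^d_{U'}$ of dimension less than $d$ is disjoint from the section $t$ for almost all $t\in(P')^d$.*

For each irreducible component of $Z$, the values $t_1\in P'$ for which the hyperplane $x_1=t_1$ contains that component form a null set. Indeed, this set is empty or a coset of a subgroup of infinite index. For all other $t_1$, cutting with the hyperplane lowers the dimension. After $d$ steps the intersection is empty.

The sets used here are measurable. Disjointness means that some power of $w$ lies in an ideal of $R$ whose generators depend continuously on the parameters, and for each power this is a closed condition. ∎

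**Lemma 3.2.** *Let $a$ be transversal. Each point of $\mathfrak t$ above a zero of $D(a)$ in $U$ lies on exactly one root hyperplane, and $U\times_{\mathfrak c}\mathfrak t$ is regular. Every $\phi\in\mathfrak A_E$ with $\chi(\phi)=a$ is regular at all points of $U$.*

*Proof.* Extend the local ring at a zero of $D(a)$ to a complete discrete valuation ring $O$ with the same uniformiser and algebraically closed residue field. Then $E$ becomes trivial. Take any $\phi\in\mathfrak g(O)$ above $a$; one exists by (G1). Let $\mathfrak l$ be the Levi subalgebra centralising the semisimple part of its reduction. By Hensel's lemma we may conjugate $\phi$ into $\mathfrak l(O)$.

Now $D(a)$ is a unit times the discriminant of the component $\phi'$ of $\phi$ in $[\mathfrak l,\mathfrak l]$. All basic invariants of $\phi'$ lie in the maximal ideal. The degree of the discriminant is the number of roots, which exceeds the degree of every basic invariant unless $[\mathfrak l,\mathfrak l]=\mathfrak{sl}_2$. As the zero is simple, we are in this last case, and $\det\phi'$ is a uniformiser. So $\phi'$ has nonzero reduction, which means that $\phi$ is regular. The cover is locally obtained by adjoining a square root of $\det\phi'$. ∎

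By (G2), for transversal $a$ the isomorphism classes of pairs $(E,\phi)$ with $\chi(\phi)=a$ are therefore in bijection with $H^1(U,J_a)$. The stabiliser $K_\phi$ of $\phi$ in $K$ is $J_a(R)$, and its centraliser $\mathfrak A_\phi$ in $\mathfrak A$ is $\operatorname{Lie}J_a$.

### 3.2. Two index computations

Fix such a pair. Write $d=d\chi_\phi:\mathfrak A\to\mathfrak B$ and $\delta=[\,\cdot\,,\phi]:\mathfrak A\to\mathfrak A$.

**Lemma 3.3.** *The indices $[\mathfrak B:d\mathfrak A]$ and $[\ker d:\delta\mathfrak A]$ are finite and equal.*

*Proof.* For a bounded exact complex $C$ of vector bundles on $U$, the complex of global sections has cohomology of finite length. Let $e(C)$ be the alternating sum of these lengths. By (G1) and Lemma 3.2, $\phi$ defines such a complex,
$$C:\quad0\to\mathcal O^r\to\operatorname{ad}E\to\operatorname{ad}E\to\mathcal O^r\to0.$$
Taking sections is left exact, so the lemma amounts to $e(C)=0$.

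We first show that $e(C\otimes L)=e(C)$ for every line bundle $L$. The only property of $C$ we use is that the sum of its even terms is isomorphic to the sum of its odd terms. This is preserved by twisting, so we may take $L=\mathcal O(-z)$.

The quotients $\Lambda^i=H^0(C^i)/H^0(C^i(-z))$ form a complex of compact open subgroups in the exact complex $C\otimes\kappa(z)$. Its Euler characteristic is $e(C)-e(C(-z))$. The isomorphism between even and odd terms matches these subgroups. Hence $q^{e(C)-e(C(-z))}$ is, up to inversion, the absolute value of the determinant of $C\otimes\kappa(z)$ relative to this isomorphism. That determinant is the value at $z$ of an element of $H^0(U,\mathcal O)^\times=R^\times$, so it has absolute value one.

Next let $\omega$ be the line bundle defined by $\operatorname{Hom}_P(R,P)$. The sections of $C^*\otimes\omega$ form the $P$-dual of the complex of free $P$-modules $H^0(C)$. For a $P$-module of finite length only $\operatorname{Ext}^2_P(-,P)$ is nonzero, and it preserves length. Thus $e(C^*\otimes\omega)=e(C)$. Since $C^*$ is isomorphic to an odd shift of $C$, we find $e(C)=-e(C\otimes\omega)=-e(C)$. ∎

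**Lemma 3.4.** *For all $n\ge1$,*
$$\frac{[K_\phi:K_\phi\cap K_n]}{[\mathfrak A_\phi:\mathfrak A_\phi\cap\mathfrak A_n]}=\frac{|J_a(k)|}{q^r}.$$

*Proof.* For $g\in K$ we have $g\phi-\phi g=g\xi$ with $\xi=\phi-g^{-1}\phi g\in\mathfrak A$. The component of $g\xi$ in $\mathfrak A$ is $[\lambda(g),\phi]$. If $g\in K_1$, the linear map sending $\xi$ to this component is the identity modulo $\mathfrak m$, hence bijective. So $g\in K_1$ commutes with $\phi$ if and only if $\lambda(g)$ does.

By Proposition 2.4, $\lambda$ restricts to a bijection $K_\phi\cap K_1\to\mathfrak A_\phi\cap\mathfrak A_1$ that matches the cosets of each level. The left side of the formula is therefore the factor by which
$$\lambda:J_a(R)\to\operatorname{Lie}J_a$$
multiplies the Haar probability measures near the identity.

This map does not depend on the pair $(E,\phi)$, because all pairs above $a$ are locally isomorphic and $\lambda$ is equivariant. Neither do the topologies. On $\operatorname{Lie}J_a$ this is the Artin–Rees lemma. The inclusion $J_a(R)\to\mathcal E$ is given by regular functions on $J_a$, so it is continuous, and hence an embedding by compactness.

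We may thus take the trivial torsor with Kostant's element. Then $J_a$ is a smooth closed subgroup of $G_R$, and the formula for $n=1$ is immediate. ∎

### 3.3. The density

Give $\mathfrak B$ its Haar probability measure, and put $\mathfrak B_n=\mathfrak m^n\mathfrak B$.

**Theorem 3.5 (Class number formula).** *The measure $\mu_G$ is concentrated on the transversal elements. For transversal $a$ the group $H^1(U,J_a)$ is finite, and in a neighbourhood of $a$ the measure $\mu_G$ has constant density*
$$q^r\,\frac{|H^1(U,J_a)|}{|J_a(k)|}.$$

*Proof.* The first statement is Lemma 3.1. Fix $(E,\phi)$ above $a$. By Lemma 3.3 and the Artin–Rees lemma there is $c\ge1$ such that, for all $n\ge c$,
$$\mathfrak B_n\subset d\mathfrak A_{n-c},\qquad\ker d\cap\mathfrak A_n\subset\delta\mathfrak A_{n-c}.\tag{3.1}$$
Take any $N>2c$.

*Step 1: $\chi$ maps the uniform measure on $\phi+\mathfrak A_N$ to the uniform measure on $a+d\mathfrak A_N$.*

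Let $\psi\in\phi+\mathfrak A_N$ and $\eta\in\mathfrak A_n$, with $n\ge N$. Then
$$\chi(\psi+\eta)-\chi(\psi)-d\eta\in\mathfrak B_{n+N}\subset d\mathfrak A_{n+1}.$$
So $\psi+\mathfrak A_n$ maps into one coset of $d\mathfrak A_n$, and the cosets of $\mathfrak A_{n+1}$ inside it are distributed evenly over the cosets of $d\mathfrak A_{n+1}$ inside that coset. The claim follows by induction on $n$, since the groups $d\mathfrak A_n$ form a basis of neighbourhoods of zero.

*Step 2: if $\psi\in\phi+\mathfrak A_N$ and $\chi(\psi)=a$, then $\psi$ is conjugate to $\phi$ under $K_{N-c}$.*

Suppose $\eta=\psi-\phi\in\mathfrak A_n$ with $n\ge N$. Then $d\eta\in\mathfrak B_{2n}$. By (3.1), $\eta\equiv\delta\xi\bmod\mathfrak A_{2n-c}$ for some $\xi\in\mathfrak A_{n-c}$. Proposition 2.4 provides $g\in K_{n-c}$ with $g\equiv1-\xi\bmod\mathfrak m^{2n-2c}$. Then $g\psi g^{-1}\equiv\phi\bmod\mathfrak A_{2n-2c}$. As $2n-2c>n$, iteration converges.

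Thus $K$ has open orbits on the compact set $\chi^{-1}(a)\subset\mathfrak A$, and there are finitely many. With Proposition 2.5 this shows that $H^1(U,J_a)$ is finite.

*Step 3: the stabiliser modulo $\mathfrak m^N$.*

Let $S\subset K$ be the stabiliser of $\phi+\mathfrak A_N$, and let $\mathfrak s=\delta^{-1}(\mathfrak A_N)$. Step 2 and (3.1) give
$$S=(S\cap K_{N-c})K_\phi,\qquad\mathfrak s=(\mathfrak s\cap\mathfrak A_{N-c})+\mathfrak A_\phi.$$
The isomorphism $K_{N-c}/K_N\cong\mathfrak A_{N-c}/\mathfrak A_N$ identifies $(S\cap K_{N-c})/K_N$ with $(\mathfrak s\cap\mathfrak A_{N-c})/\mathfrak A_N$. Hence Lemma 3.4 yields
$$[S:K_N]=[\mathfrak s:\mathfrak A_N]\,\frac{|J_a(k)|}{q^r}.$$
The kernel and cokernel of $\delta$ on the finite group $\mathfrak A/\mathfrak A_N$ have the same order. Using (3.1) and then Lemma 3.3, we get
$$[\mathfrak s:\mathfrak A_N]=[\mathfrak A:\delta\mathfrak A+\mathfrak A_N]=[\mathfrak A:\ker d+\mathfrak A_N]\,[\ker d:\delta\mathfrak A]=[\mathfrak B:d\mathfrak A_N].$$

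*Step 4: the contribution of an orbit.*

The $K$-translates of $\phi+\mathfrak A_N$ are $[K:S]$ cosets, each of volume $1/[K:K_N]$. Their union has volume $1/[S:K_N]$. By Steps 1 and 3, its image measure has density
$$\frac{[\mathfrak B:d\mathfrak A_N]}{[S:K_N]}=\frac{q^r}{|J_a(k)|}$$
on $a+d\mathfrak A_N$.

Choose $N$ large enough for all of the finitely many pairs above $a$. By Step 2, distinct orbits give disjoint open sets. The complement of these sets in $\bigsqcup_E\mathfrak A_E$ is compact, and its image misses a neighbourhood of $a$. Summing over $H^1(U,J_a)$ finishes the proof. ∎

## 4. Langlands duality

### 4.1. Duality of class numbers

Let $\bar U$ be the punctured spectrum of the strict henselisation of $R$. We need the following form of Poincaré duality.

**Theorem 4.1 (Local duality).** *Let $n$ be prime to $p$, let $j:U^\circ\to U$ be a dense open subset, and let $\mathcal F$ be a locally constant constructible sheaf of $\mathbb Z/n$-modules on $U^\circ$. Put $\mathcal F'=\mathcal Hom(\mathcal F,\mu_n^{\otimes2})$. There are natural perfect pairings of finite groups*
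$$H^i(\bar U,j_*\mathcal F)\times H^{3-i}(\bar U,j_*\mathcal F')\to\mathbb Z/n,\qquad H^i(U,j_*\mathcal F)\times H^{4-i}(U,j_*\mathcal F')\to\mathbb Z/n,$$
*of which the first is invariant under Frobenius.*

The first pairing is Grothendieck's local duality, established for excellent rings by Gabber [ILO, Exp. XIII and XVII], combined with the identity $R\mathcal Hom(j_*\mathcal F,\mu_n^{\otimes2})=j_*\mathcal F'$ of [De, Théorème 1.3]. The second follows by the Hochschild–Serre sequence. See also Saito [Sa].

Write $J^\vee$ for the regular centraliser of $G^\vee$. The two groups have the same transversal elements.

**Proposition 4.2.** *For transversal $a$,*
$$\frac{|H^1(U,J_a)|}{|J_a(k)|}=\frac{|H^1(U,J^\vee_a)|}{|J^\vee_a(k)|}.$$

*Proof.* We drop the subscript $a$. The invariant form gives $W$-equivariant isogenies between $T$ and $T^\vee$. By (G3), their doubles induce homomorphisms
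$$J\rightleftarrows J^\vee\tag{4.1}$$
whose composites are multiplication by an integer prime to $p$. So the $p$-parts of the two sides agree. Fix a prime $\ell\ne p$, and write $|\cdot|^{(\ell)}$ for the order of the $\ell$-primary part of a finite group.

*Reduction.* A root is divisible by $2$ in the character lattice only if it is a long root of a direct factor $Sp_{2n}$ of $G$, with $n\ge1$. The product of these factors splits off over $\mathbb Z_q$, and its dual has no divisible roots. The statement is multiplicative in $G$ and symmetric in $G$ and $G^\vee$. We may therefore assume that no root of $G$ is divisible.

Then $\ker\alpha$ is connected for every root $\alpha$, so $J$ has connected fibres on $U$ by (G3) and Lemma 3.2. Dually, all coroots of $G^\vee$ are injective, so $J^\vee=J^{\vee,1}$ on $U$.

Let $j:U^\circ\to U$ be the complement of the zeros of $D(a)$. On $U^\circ$ the groups $J$ and $J^\vee$ are dual tori. Since $U\times_{\mathfrak c}\mathfrak t$ is regular,
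$$J^1[\ell^n]=j_*j^*J[\ell^n],\qquad J^\vee[\ell^n]=j_*j^*J^\vee[\ell^n].$$
The quotients $J^1[\ell^n]/J[\ell^n]$ are killed by $2$, so the transition maps between them are zero. Theorem 4.1 now shows that
$$\mathbb H^i:=\varprojlim_nH^i(U,J[\ell^n])\quad\text{is Pontryagin dual to}\quad H^{4-i}(U,J^\vee[\ell^\infty]).\tag{4.2}$$

*The groups $\mathbb H^i$.* Multiplication by $\ell$ is surjective on the étale sheaf $J$. The Kummer sequences and the finiteness of $H^1(U,J)$ give
$$\mathbb H^0=0,\qquad|\mathbb H^1|=|J(k)|^{(\ell)},\qquad|\mathbb H^2_{\rm tors}|=|H^1(U,J)|^{(\ell)}.$$
Each stalk of $J^\vee$ has an $\ell$-divisible subgroup of finite index. Hence the sequence
$$0\to J^\vee[\ell^\infty]\to J^\vee\to J^\vee\otimes\mathbb Z[1/\ell]\to0$$
is exact. Its last map is surjective on global sections, because $J^\vee(U)$ is an extension of a finite group by a pro-$p$ group. With (4.2) this gives
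$$|\mathbb H^4|=|J^\vee(k)|^{(\ell)},\qquad|\mathbb H^3|=|H^1(U,J^\vee)|^{(\ell)}.$$

*The Euler characteristic.* Define $\bar{\mathbb H}^i$ in the same way on $\bar U$. These are finitely generated $\mathbb Z_\ell$-modules, zero unless $0\le i\le3$, and there is an exact sequence
$$\cdots\to\mathbb H^i\to\bar{\mathbb H}^i\xrightarrow{1-F}\bar{\mathbb H}^i\to\mathbb H^{i+1}\to\cdots.$$
The alternating sum of the ranks of the $\mathbb H^i$ is therefore zero. All but $\mathbb H^2$ are finite, so $\mathbb H^2$ is finite too. Consequently
$$\prod_i|\mathbb H^i|^{(-1)^i}=\prod_i\bigl|\det(1-F\mid\bar{\mathbb H}^i\otimes\mathbb Q_\ell)\bigr|_\ell^{(-1)^i}.$$
By Theorem 4.1 and the isogenies (4.1), the spaces $\bar{\mathbb H}^i\otimes\mathbb Q_\ell$ and $\bar{\mathbb H}^{3-i}\otimes\mathbb Q_\ell$ are dual. The eigenvalues of $F$ on them are mutually inverse $\ell$-adic units, so the factors for $i$ and $3-i$ cancel. Hence $|\mathbb H^2|\,|\mathbb H^4|=|\mathbb H^1|\,|\mathbb H^3|$, which is the $\ell$-part of the proposition. ∎

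*Proof of Theorem 2.2.* By Theorem 3.5 and Proposition 4.2, the two measures agree on an open set containing all transversal elements. The complement of this set is null for both. ∎

### 4.2. From masses to numbers

For a maximal torus $S$ of $A_E$, let $W_E$ be the quotient of its normaliser by its centraliser in $A_E(\bar k)$.

**Lemma 4.3.** *Every class in $\mathcal M(G)^F$ contains a torsor $E$ on $U$. If $S$ is a maximal torus of $A_E$ defined over $k$, the masses of the torsors on $U$ in this class add up to*
$$\frac1{|W_E|}\sum_{w\in W_E}\frac{q^{\dim S}}{|S^{wF}|}.$$

*Proof.* Represent the class over an extension $k'$ of degree $n$, together with an isomorphism $\theta$ covering Frobenius. Then $\theta^n\in K$, and after enlarging $k'$ we have $\theta^n\in K_1$.

Suppose $\theta^n\in K_i$. Conjugation by $\theta$ is a semilinear action of $\operatorname{Gal}(k'/k)$ on the $k'$-vector space $K_i/K_{i+1}$, and it fixes the class of $\theta^n$. Such a module is cohomologically trivial, so $(h\theta)^n\in K_{i+1}$ for some $h\in K_i$. In the limit we obtain a descent datum, hence a torsor $E$ on $U$. The same filtration shows that the forms of $E$ are classified by $H^1(k,A_E)$.

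By Lang's theorem, the sum of the masses is the average over $x\in\pi_0(A_E)$ of $q^{\dim A_E}/|(A_E^0)^{xF}|$. For a connected group, $q^{\dim}$ divided by the number of rational points is the average of $q^{\dim S}/|S^{wF}|$ over the Weyl group. Indeed, both quantities depend only on the reductive quotient, where the identity is Steinberg's count of rational maximal tori [St, §14]. Combining the two averages gives the formula. ∎

For a subset $\Theta$ of the set $\Delta$ of simple roots, let $L_\Theta$ be the standard Levi subgroup and $Z_\Theta$ its connected centre. Consider the groupoid of pairs $(\Theta,x)$ with $x\in\mathcal M(L_\Theta)$ indecomposable. Its arrows $(\Theta,x)\to(\Theta',x')$ are the elements $w\in W$ with $w\Theta=\Theta'$ and $wx=x'$.

**Lemma 4.4.** *Induction identifies the isomorphism classes of this groupoid with $\mathcal M(G)$. If $(\Theta,x)$ induces $E$, then $Z_\Theta$ is a maximal torus of $A_E$, and the automorphism group of $(\Theta,x)$ is $W_E$.*

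*Proof.* We extend $k$ whenever necessary. We claim that a torus $S\subset A_E$ lifts to an action of $S$ on $E$, uniquely up to conjugation by $K_1$.

The torus is given by orthogonal idempotents in $\mathcal E/\mathfrak m\mathcal E$, indexed by finitely many characters. Choose $t\in S(k)$ that separates these characters, and also separates the zero character and the weights they produce on $Y$. Its order is prime to $p$ and $K_1$ is a pro-$p$ group. So $t$ lifts to an element of $K$ of the same order, uniquely up to conjugation by $K_1$. The spectral idempotents of the lift define an action of $S$ on $V_E$. This action fixes $s$ by the choice of $t$, and any lift of $S$ is recovered in this way. This proves the claim.

Homomorphisms from a torus to $G$ are rigid and $U$ is connected. An action of $S$ on $E$ is therefore the same as a homomorphism $S\to G$, up to conjugacy, together with a reduction of $E$ to its centraliser, which is a Levi subgroup. Conversely, a reduction to $L_\Theta$ embeds $Z_\Theta$ in $A_E$. By the claim, $Z_\Theta$ is a maximal torus exactly when the reduction is indecomposable. In particular every class is induced from some pair.

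Suppose two pairs induce isomorphic torsors. Maximal tori of $A_E$ are conjugate and lifts are unique, so the isomorphism can be chosen to carry $Z_\Theta$ to $Z_{\Theta'}$. Locally it is given by elements of $G$ conjugating $L_\Theta$ to $L_{\Theta'}$. These lie in a single coset $wL_\Theta$ with $w\Theta=\Theta'$, and then $wx=x'$. For a single pair, the same argument identifies its automorphisms with $W_E$. ∎

*Proof of Theorem 2.1.* Finiteness follows from Lemma 4.3 and Proposition 2.5.

Let $n_\Theta$ be the number of $w\in W$ with $w\Theta\subset\Delta$. For $w\sigma\Theta=\Theta$, let $L_{\Theta,w}$ be the quasi-split form of $L_\Theta$ defined by $w\sigma$, and let $Z_{\Theta,w}$ be its connected centre. Its Frobenius acts on $\mathcal M(L_\Theta)$ as $wF$. For a function $\tau$ of tori over $k$, consider
$$\sum_{\Theta\subset\Delta}\frac1{n_\Theta}\sum_{w:\ w\sigma\Theta=\Theta}\tau(Z_{\Theta,w})\,I(R,L_{\Theta,w}).\tag{4.3}$$
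By Lemma 4.4, a class $E\in\mathcal M(G)^F$ is represented by $n_\Theta/|W_E|$ pairs. For each of them, the elements $w$ such that $wF$ fixes the pair form a coset of $W_E$. Thus (4.3) equals $N(R,G)$ when $\tau=1$. By Lemma 4.3, it equals $\mu_G(\mathfrak B)$ when $\tau(S)=q^{\dim S}/|S(k)|$.

The index set of (4.3) is the same for $G^\vee$. Corresponding Levi subgroups are dual, and their connected centres are isogenous, so they have equally many points. The term $\Theta=\Delta$ is a nonzero multiple of $I(R,G)$, with the same coefficient for $G^\vee$. Theorem 2.2 and induction on $|\Delta|$ now give $I(R,G)=I(R,G^\vee)$. Taking $\tau=1$ gives $N(R,G)=N(R,G^\vee)$. ∎

## 5. Examples and applications

### 5.1. Automorphic Lie algebras on Riemann surfaces

**Example 5.1 (The sphere).** Let $G$ be split, let $B\Gamma\subset SL_2(k)$ have order prime to $p$, and put $R=k[[X,Y]]^{B\Gamma}$. A torsor on $U$ is an equivariant torsor on the punctured formal plane. It extends over the origin [CS, Théorème 6.13], and the extension is trivial as a torsor by Lang's theorem and Hensel's lemma. As the congruence subgroup is pro-$p$, we find
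$$H^1(U,G)=\operatorname{Hom}(B\Gamma,G(k))/G(k),\qquad\mathfrak A_E=\mathfrak g[[X,Y]]^{B\Gamma}.$$
For large $p$ and sufficiently large $k$, the set $\mathcal M(G)$ is in bijection with the conjugacy classes of homomorphisms $B\Gamma\to G(\mathbb C)$, and $F$ acts trivially on it. Theorem 2.1 then gives the equality conjectured in [KT] and proved in [JW].

For semisimple $G$, the indecomposable classes are those with $\mathfrak g^{B\Gamma}=0$, which are called regular in [Kn]. For instance, the binary icosahedral group has three regular homomorphisms to $Sp_6$, with irreducible constituents of dimensions $6$, $2+4$ and $2'+4$. It also has three to $SO_7$, namely $3+4$, $3'+4$ and $1+3+3'$.

**Example 5.2 (Arbitrary genus).** Let a finite group $\Gamma$ act on a smooth projective geometrically connected curve $C$ over $k$ and on an ample line bundle $\mathcal L$, freely outside the zero section. Let $R$ be the completion of the ring of invariant forms $\bigoplus_nH^0(C,\mathcal L^n)^\Gamma$, and let $G$ be split. A homomorphism $\Gamma\to G(k)$ defines a torsor on $U$ whose Lie algebra is the completion of
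$$\bigoplus_n\bigl(\mathfrak g\otimes H^0(C,\mathcal L^n)\bigr)^\Gamma.$$
In general these torsors are only a part of $\mathcal M(G)$, and Theorem 2.1 applies to the whole set. For example, reflexive modules of rank $2n$ with a symplectic form and reflexive modules of rank $2n+1$ with a special orthogonal structure have equally many geometric classes fixed by Frobenius.

### 5.2. A fundamental lemma in two variables

**Corollary 5.3.** *Let $A$ be a finite local ring with residue field $k$ whose maximal ideal is generated by two elements. For every $a\in\mathfrak c(A)$,*
$$\#\{x\in\mathfrak g(A):\chi(x)=a\}=\#\{x\in\mathfrak g^\vee(A):\chi(x)=a\}.$$

*Proof.* The ring $A$ is a quotient of a regular ring $R=\mathbb Z_q[[X,Y]]/(p-g)$ with $g\in(X,Y)$. As in Example 5.1, all torsors on $U$ are trivial. Dividing Theorem 2.2 by the total mass shows that the Haar probability measures on $\mathfrak g(R)$ and $\mathfrak g^\vee(R)$ have the same image in $\mathfrak c(R)$. Reduce to $A$ and use $|\mathfrak g(A)|=|\mathfrak g^\vee(A)|$. ∎

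Thus as many matrices in $\mathfrak{sp}_{2n}(A)$ have a given characteristic polynomial $a(t)$ as matrices in $\mathfrak{so}_{2n+1}(A)$ have characteristic polynomial $t\,a(t)$.

For a complete discrete valuation ring $O$, the density of the image of Haar measure on $\mathfrak g(O)$ is the normalised stable orbital integral of the characteristic function of $\mathfrak g(O)$. The case where $A$ is a quotient of $O$ is therefore the non-standard fundamental lemma [Ng, Théorème 2] for dual groups and large $p$. It is obtained here directly in both equal and mixed characteristic.

### 5.3. Average class numbers

**Corollary 5.4.** *Let $R$ be regular, with $p$ large in terms of $n$. For a Haar random monic polynomial $a\in R[t]$ with $a\equiv t^n\bmod\mathfrak m$, the ring $R[t]/(a)$ is almost surely normal, and its divisor class group has expected order*
$$\prod_{i=2}^n(1-q^{-i})^{-1}.$$

*Proof.* Take $G=GL_n$. Since $\chi$ is smooth along Kostant's section, $\mu_G$ dominates a multiple of Haar measure, so almost all $a$ are transversal. For these, $R[t]/(a)$ is normal, $H^1(U,J_a)$ is its class group, and $|J_a(k)|=q^{n-1}(q-1)$.

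The set of polynomials in question has Haar measure $q^{-n}$. Its $\mu_G$-measure is $q^{n^2-n}/|GL_n(k)|$, because there are $q^{n^2-n}$ nilpotent matrices over $k$. Now apply Theorem 3.5. ∎

## 6. Discussion and further research directions

Theorem 2.1 equates two numbers but provides no bijection. For Kleinian singularities, the refined conjecture of [KT] predicts a Fourier transform that exchanges obstruction classes with twists by the centre. We have not treated this refinement, nor actions by outer automorphisms. Theorem 4.1 supplies the pairing that such a refinement would use on a general singularity.

It would be interesting to compute $I(R,G)$ when $R$ is the cone over a curve. We expect a relation with the counts of indecomposable bundles in [Sc], and through them with the mirror symmetry of Hausel and Thaddeus [HT] and its version for general groups proposed in [BDIKP]. We have not proved such a relation.

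The bound on $p$ comes from spreading out the data of Section 2.2 and is not explicit. At a prime that divides the degree of the isogeny (4.1), a proof along these lines would need a duality for the $p$-part of the class groups. We do not know whether Theorem 2.1 holds at such primes.
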